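\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\dep}{\operatorname{depth}}

\begin{document}

\title{\bf Approximating the Cheapest $k$-Edge-Connected Spanning Multi-Subgraph of a Directed Graph within $1+o(1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a strongly connected directed graph with nonnegative edge costs. We consider the problem of buying copies of its edges, at minimum total cost, so as to form a $k$-edge-connected spanning multigraph. In undirected graphs this problem is known to admit an approximation ratio that tends to $1$ as $k$ grows. In directed graphs such a ratio was known for unit costs, while for general costs the best ratio was $2$. We present a deterministic polynomial-time algorithm with ratio $1+O((\log k)^{-1/3})$ for directed graphs with arbitrary costs. The guarantee does not depend on the size of the graph. It holds relative to the cut relaxation, whose integrality gap therefore tends to $1$. The algorithm breaks a fractional solution into long walks, samples whole walks, and repairs the cuts that remain deficient.
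\end{abstract}

\section{Introduction}
\label{sec:introduction}

Let $G=(V,E)$ be a strongly connected directed graph (digraph) with $n\ge 2$ vertices and edge costs $c\ge 0$. A digraph is \emph{$k$-edge-connected} if it has $k$ edge-disjoint paths from every vertex to every other vertex. Equivalently, at least $k$ edges enter every nonempty proper subset of its vertices. In the \emph{$k$-edge-connected spanning multi-subgraph} problem (\textsf{kECSM}) we seek a cheapest multiset of edges of $G$ that forms a $k$-edge-connected digraph on $V$. Every copy of an edge is paid for. If each edge can be bought only once, we obtain the spanning subgraph problem (\textsf{kECSS}).

Write $\delta^-(Y)$ and $\delta^+(Y)$ for the sets of edges that enter and leave $Y$. We call a vector $x\in\mathbb{R}_{\ge 0}^E$ \emph{$k$-feasible} if
\[
x(\delta^-(Y))\ge k \qquad\text{for all } \emptyset\ne Y\subsetneq V .
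\]
The solutions of \textsf{kECSM} are the integral $k$-feasible vectors. The \emph{cut relaxation} minimizes $c(x)=\sum_e c(e)x(e)$ over all $k$-feasible vectors, and it can be solved in polynomial time.

There is a classical $2$-approximation. Fix a root, buy the cheapest network with $k$ edge-disjoint paths from the root to every vertex, and do the same in the reverse direction. Both halves can be computed exactly, but they may have little in common. To approach a ratio of $1$, almost everything we buy has to serve both directions.

Georgiadis, Italiano, Papadopoulos and Parotsidis~\cite{GIPP} studied the smallest subgraphs that preserve $2$-edge-connectivity in digraphs. They ended by asking whether such problems admit better approximations at higher connectivity, as unit-cost \textsf{kECSS} does. In this paper we show that this improvement survives arbitrary costs in the spanning problem \textsf{kECSM}.

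\subsection{Related work}
\label{sec:related-work}

For digraphs with general costs, the ratio $2$ goes back to Frederickson and J\'aJ\'a~\cite{FJ} for $k=1$. For larger $k$ it follows from Edmonds' theory of branchings~\cite{Edmonds}; see also~\cite{KV}. To our knowledge, no smaller ratio has been published for directed \textsf{kECSM} with any constant $k$. For $k=1$ the cut relaxation has integrality gap at least $3/2$~\cite{LGS}.

More is known for unit costs. Cheriyan and Thurimella~\cite{CT} gave a ratio of $1+O(1/\sqrt k)$ for \textsf{kECSS} in simple digraphs. Gabow et al.~\cite{GGTW} obtained $1+2/k$, and Laekhanukit et al.~\cite{LGS} obtained $1+1/k$. These analyses compare an additive loss of $o(kn)$ edges with the lower bound of $kn$ edges, so they do not apply to general costs. For $k=1$, Vetta's ratio of $3/2$~\cite{Vetta} was recently improved by a very small constant by Hajiaghayi and Yun~\cite{HY}.

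In undirected graphs with general costs, Karger's sampling theorem~\cite{Karger} gives a ratio of $1+O(\sqrt{(\log n)/k})$ for $k=\Omega(\log n)$. Pritchard~\cite{Pritchard} conjectured that $1+O(1/k)$ is achievable for \textsf{kECSM}. Karlin et al.~\cite{KKOZ} proved $1+O(1/\sqrt k)$ by sampling spanning trees and repairing deficient cuts, and Hershkowitz et al.~\cite{HKZ} proved the conjecture by iterative rounding. These arguments rely on the structure of undirected cuts.

\subsection{Our results}
\label{sec:our-results}

We show that every $k$-feasible vector $x$ can be rounded, in deterministic polynomial time, to an integral $k$-feasible vector of cost at most
\[
\bigl(1+O((\log k)^{-1/3})\bigr)\,c(x)
\]
(Theorem~\ref{theorem:main}). Hence for every $\eps>0$ there is a constant $k_0$ such that directed \textsf{kECSM} has a $(1+\eps)$-approximation for all $k\ge k_0$, on digraphs of any size. This is a directed counterpart of the results of~\cite{KKOZ,HKZ}, with a much slower rate of convergence. The result is asymptotic: our constants improve on $2$ only when $k$ is very large.

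Independent rounding of edges fails in digraphs, even when $k$ is much larger than $\log n$. Join $r$ to $t$ by $2k$ long internally disjoint paths whose edges have value $1/2$. Add edges of value $k$ from $t$ to all other vertices and from all other vertices to $r$. This vector is $k$-feasible. However, if every path edge is kept independently with probability $0.9$, then with high probability $t$ is unreachable from $r$. Here the right objects to sample are whole paths.

Our algorithm finds such objects in general. Mader's construction of $k$-edge-connected digraphs~\cite{Mader74,Mader82} gives an order of the vertices and a family of walks that connect each vertex to earlier vertices in both directions. We sample these walks and then repair the result, following the sample-and-repair outline of~\cite{KKOZ}. There are two obstacles. A walk may visit one vertex many times, which spoils concentration. Also, a long walk almost surely contains some undersampled vertex, and we cannot afford to buy the walk again for its sake. We control both by one quantity, the number of nested closed subwalks around an edge. After a cheap modification of the walks, its cost-weighted average is bounded independently of $n$.

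Section~\ref{sec:preliminaries} collects the known results that we use. Section~\ref{sec:algorithm} gives the algorithm and its analysis, and Section~\ref{sec:concluding} lists some open problems.

\section{Preliminaries}
\label{sec:preliminaries}

Digraphs may have parallel edges. We identify a multiset of edges with its vector of multiplicities.

\paragraph{Metric costs.}
Let $x$ be the $k$-feasible vector to be rounded. Replace $G$ by the complete digraph on $V$ in which $c(a,b)$ is the distance from $a$ to $b$ in $G$. This does not increase $c(x)$. An integral solution in the complete digraph gives one in $G$ of the same cost, by replacing every edge with a shortest path. We may assume that $x\le k$, since truncating entries at $k$ preserves $k$-feasibility. If $c(x)=0$ then $\lceil x\rceil$ is a solution of cost $0$. Otherwise add $c(x)/(kn)^2$ to the cost of every edge, which increases $c(x)$ by a factor of at most $1+1/k$. So from now on $G$ is complete, and its costs are positive and satisfy the triangle inequality.

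\paragraph{Splitting off.}
To \emph{split off} a vertex $s$ of equal indegree and outdegree, we pair its entering edges with its leaving edges, replace each pair $(a,s),(s,b)$ by a new edge $(a,b)$, and delete $s$. New edges with $a=b$ are discarded. We use two theorems of Mader; see also~\cite{FrankBook}.
\begin{itemize}
\item[(M1)] If a $K$-edge-connected digraph has at least two vertices and the deletion of any edge destroys $K$-edge-connectivity, then some vertex has indegree and outdegree exactly $K$~\cite{Mader74}.
\item[(M2)] In a $K$-edge-connected digraph, any vertex of equal indegree and outdegree can be split off so that the result is $K$-edge-connected~\cite{Mader82}. The pairing can be found in polynomial time by maximum flow computations.
\end{itemize}

\paragraph{Rooted connectivity.}
For a digraph with root $r$ and integral capacities $u$, the polytope
\[
\{\,\xi : 0\le \xi\le u,\ \ \xi(\delta^-(Y))\ge k \text{ for all } \emptyset\ne Y\subseteq V\setminus\{r\}\,\}
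\]
is integral, and a cheapest integral point can be found in polynomial time~\cite{Edmonds,Frank79,Schrijver}. This gives the following standard form of the $2$-approximation.

\begin{lemma}
\label{lemma:completion}
Given an integral vector $z\ge 0$, we can compute in polynomial time an integral vector $z'\ge0$ such that $z+z'$ is $k$-feasible and $c(z')\le 2c(y)$ for every real vector $y\ge 0$ for which $z+y$ is $k$-feasible.
\end{lemma}
\begin{proof}
Replace each edge $e$ by a free edge of capacity $z(e)$ and a parallel edge of cost $c(e)$ and capacity $k$. The point $(z,\min\{y,k\})$ lies in the polytope above, so a cheapest integral point costs at most $c(y)$. Do the same in the reverse digraph with the same root, and let $z'$ be the sum of the paid parts of the two points.
\end{proof}

\paragraph{Routes.}
We will order the vertices, and say that $a$ is \emph{older} than $b$ if $a$ comes first. A \emph{route} is a walk $R=(v_0,v_1,\dots,v_\ell)$ in $G$ with the following properties:
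\begin{itemize}
\item[(R1)] both $v_0$ and $v_\ell$ are older than each of $v_1,\dots,v_{\ell-1}$;
\item[(R2)] if $0<i<j<\ell$ and $v_i=v_j$, then $v_h$ is older than $v_i$ for some $h$ with $i<h<j$.
\end{itemize}
We allow $v_0=v_\ell$. Each position $i$ with $0<i<\ell$ is a \emph{visit} of $v_i$. The $\ell$ steps of $R$ are its \emph{links}. Links at different positions or in different routes are regarded as distinct, even if they are copies of the same edge. The cost of a route, or of a part of it, is the total cost of its links. A \emph{$K$-system} is an order of $V$ together with a multiset of routes, in which every vertex except the oldest has exactly $K$ visits in total.

\section{The approximation algorithm}
\label{sec:algorithm}

We first fix the parameters:
\[
t=\bigl\lfloor(\tfrac12\log_2 k)^{1/3}\bigr\rfloor,\qquad \eps=1/t,\qquad J=t^3,\qquad N=n^2,\qquad K=Nk .
\]
Note that $2^J\le\sqrt k$. Until Section~\ref{sec:together} we assume that $t\ge 10$ and $k\le n^4$. The other cases are easy.

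Let $D$ be the digraph with $\lfloor N(1+1/k)x(e)\rfloor$ copies of each edge $e$. Rounding down removes less than $n^2$ from any cut, so at least $N(k+1)-n^2=K$ edges of $D$ enter every nonempty proper subset of $V$. Thus $D$ is $K$-edge-connected, it has polynomial size, and
\begin{equation}
\label{eq:costD}
c(D)\le N(1+1/k)\,c(x).
\end{equation}
The algorithm has four phases.
\begin{description}
\item[Phase 1.] Extract a $K$-system from $D$ (Section~\ref{sec:routes}).
\item[Phase 2.] Modify the system, at little extra cost, so that all its routes are \emph{taut} (Section~\ref{sec:taut}).
\item[Phase 3.] Select each route with probability slightly above $1/N$, and let $z$ be the multiset of the links of the selected routes (Section~\ref{sec:sampling}).
\item[Phase 4.] Complete $z$ to a solution by Lemma~\ref{lemma:completion}.
\end{description}
Most of the work goes into showing that Phase~4 is cheap. We do this by exhibiting a cheap fractional vector $y$ such that $z+y$ is $k$-feasible. The algorithm itself never computes $y$.

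\subsection{Constructing the routes}
\label{sec:routes}

The first lemma restates Mader's construction in terms of routes.

\begin{lemma}
\label{lemma:system}
Given a $K$-edge-connected digraph $D$, we can compute in polynomial time a $K$-system whose links are distinct edges of $D$.
\end{lemma}
\begin{proof}
We use induction on the number of vertices. For one vertex we take no routes. Otherwise, delete edges as long as $D$ stays $K$-edge-connected. By (M1) there is then a vertex $s$ of indegree and outdegree $K$. Split it off by (M2), using pairs $(a_i,s),(s,b_i)$ for $i=1,\dots,K$, and take a $K$-system of the resulting digraph.

Make $s$ the youngest vertex. If the new edge $(a_i,b_i)$ is a link of some route, insert $s$ between its ends. If it is not, which includes the case $a_i=b_i$, add the route $(a_i,s,b_i)$. Now $s$ has $K$ visits, the other vertices keep theirs, and the links are distinct edges of $D$. Properties (R1) and (R2) hold because $s$ is the youngest vertex and no two of its visits are adjacent.
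\end{proof}

\subsection{Making the routes taut}
\label{sec:taut}

A \emph{loop} of a route is the part $L=(v_i,\dots,v_j)$ between two visits $i<j$ of the same vertex. This vertex is the \emph{base} of $L$, and the oldest vertex of $L$ is its \emph{top}. By (R2), the top differs from the base and occurs exactly once in $L$. If $L$ has base $u$ and top $w$, we put
\[
\gamma(L)=c(u,w)+c(w,u).
\]
By the triangle inequality, every closed walk through $u$ and $w$ costs at least $\gamma(L)$. The loop is \emph{taut} if $\gamma(L)\ge\eps\,c(L)$. A route is taut if all its loops are.

A loop that is not taut can be detached cheaply, because the rest of the route needs only its top.

\begin{lemma}
\label{lemma:taut}
A $K$-system of cost $C$ can be transformed in polynomial time into a $K$-system of taut routes of cost at most $(1+3\eps)C$.
\end{lemma}
\begin{proof}
Consider a route $R$ that is not taut. Let $L=(v_i,\dots,v_j)$ be an inclusion-minimal loop of $R$ that is not taut, with base $u$ and top $w=v_h$. Replace $L$ in $R$ by $(u,w,u)$, and create the two walks
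\[
(w,v_{i+1},\dots,v_{h-1},w)\qquad\text{and}\qquad (w,v_{h+1},\dots,v_{j-1},w),
\]
omitting either one if it has no visits. Every vertex keeps its number of visits.

The new walks satisfy (R1) because $w$ is older than all other vertices of $L$, and they inherit (R2). Their loops are loops of the old route properly contained in $L$, so they are taut by minimality.

The shortened walk $R$ still satisfies (R1). To check (R2), take two remaining visits of a vertex $v$. Before the change, an older vertex lay between them. Suppose that this occurrence was removed. Then it lay strictly inside $L$, so $w$ is older than $v$. Hence neither visit is at position $h$, and the two visits lie on opposite sides of $w$. So (R2) holds.

By the triangle inequality, the new routes cost at most $c(L)+\gamma(L)$ together. The cost of $R$ drops by $c(L)-\gamma(L)$. So the total cost rises by at most $2\gamma(L)$.

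We repeat this step on $R$ until it is taut. Each step removes at least one visit from $R$, since a loop $(u,w,u)$ is taut. Each step also lowers the cost of $R$ by more than $(1/\eps-1)\gamma(L)$. Therefore the values $\gamma(L)$ over all steps add up to at most $\eps/(1-\eps)$ times the original cost of $R$. The lemma follows because $2\eps/(1-\eps)\le3\eps$.
\end{proof}

\subsection{Nested loops in a taut route}
\label{sec:depth}

A \emph{chain} is a sequence $L_1\subset L_2\subset\dots\subset L_d$ of nested loops of one route in which the top of each loop is older than the top of the previous one. The \emph{depth} of a link $e$, denoted by $\dep(e)$, is the maximum length of a chain all of whose loops contain $e$. It is $0$ if no loop contains $e$.

The next lemma is what makes our bounds independent of $n$. Its proof adapts the greedy selection of the Vitali covering lemma, and a packing estimate of Carleson type, both familiar from harmonic analysis~\cite{Stein}.

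\begin{lemma}
\label{lemma:depth}
If $R$ is a taut route, then $\sum_{e\in R}c(e)\dep(e)\le 9\,c(R)/\eps^2$.
\end{lemma}
\begin{proof}
First we note that costs grow geometrically along a chain. The top of $L_{i+1}$ does not occur in $L_i$. Hence, by skipping $L_i$ inside $L_{i+1}$, we get a closed walk through the base and the top of $L_{i+1}$. It follows that $c(L_{i+1})-c(L_i)\ge\gamma(L_{i+1})\ge\eps\,c(L_{i+1})$, and so
\begin{equation}
\label{eq:growth}
c(L_{i+1})\ge \frac{c(L_i)}{1-\eps}\ge \exp(\eps)\,c(L_i).
\end{equation}

Next we select a family $\mathcal F$ of loops by the following recursive procedure, which starts with $B=R$. Given a contiguous part $B$ of the route, repeatedly select a loop of maximum cost among the loops in $B$ that share no link with those already selected for $B$. When none is left, divide each selected loop $F$ at its top into two halves, and apply the procedure to each half.

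The \emph{spine} of $F\in\mathcal F$ consists of the links of $F$ that lie in no loop selected for its two halves. These links form a closed walk through the base and the top of $F$, so they cost at least $\gamma(F)\ge\eps\,c(F)$. Different members of $\mathcal F$ have disjoint spines. Therefore
\begin{equation}
\label{eq:packing}
\sum_{F\in\mathcal F}c(F)\le c(R)/\eps .
\end{equation}

We now assign every loop $L$ of $R$ to a member of $\mathcal F$. Suppose that $L$ lies in a part $B$ to which the procedure was applied, initially $B=R$. By the greedy rule, $L$ shares a link with some loop $F$ selected for $B$ such that $c(F)\ge c(L)$. There are three cases.
\begin{itemize}
\item[(i)] $L\subseteq F$ and $L$ contains the top of $F$. Then $L$ and $F$ have the same top, and we assign $L$ to $F$.
\item[(ii)] $L\not\subseteq F$. Then $L$ contains one of the two ends of $F$, and we assign $L$ to that end.
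\item[(iii)] $L$ lies in one half of $F$. Then we continue with this half as $B$.
\end{itemize}

Lay $R$ out on a real interval of length $c(R)$, so that each link $e$ occupies an interval of length $c(e)$. Take an interior point $\tau$ of a link $e$, and a chain of $\dep(e)$ loops that contain $e$. For each $F\in\mathcal F$, at most one loop of the chain is assigned to $F$ by case (i), and this happens only if $\tau$ lies in $F$. Now let $a$ be the coordinate of an end of $F$. Every loop of the chain that is assigned to this end contains both $\tau$ and $a$, so its cost lies between $|\tau-a|$ and $c(F)$. There is no such loop if $|\tau-a|>c(F)$. Otherwise, by \eqref{eq:growth}, the number of such loops is at most
\[
1+\frac1\eps\ln\frac{c(F)}{|\tau-a|}.
\]
The integral of this expression over $|\tau-a|\le c(F)$ equals $2(1+1/\eps)c(F)$. Integrating over all $\tau$ and using \eqref{eq:packing}, we obtain
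\[
\sum_{e\in R}c(e)\dep(e)\le\sum_{F\in\mathcal F}\Bigl(1+4\bigl(1+\tfrac1\eps\bigr)\Bigr)c(F)\le\frac{9\,c(R)}{\eps^2}. \qedhere
\]
\end{proof}

The \emph{gap} of a visit of $v$ is the part of its route that ends at this visit and starts at the previous visit of $v$, or at the beginning of the route if there is no previous visit. The oldest vertex of the gap is the \emph{anchor} of the visit. By (R1) and (R2), the anchor is older than $v$ and occurs exactly once in the gap. Different visits of the same vertex have link-disjoint gaps.

A link is \emph{deep} if its depth exceeds $J$. A visit is \emph{covered} if all links of its gap are deep.

\begin{lemma}
\label{lemma:multiplicity}
In any route, each vertex has at most $2^J$ visits that are not covered.
\end{lemma}
\begin{proof}
The gaps of the visits of $v$, except the first, are consecutive loops with base $v$. The union of any nonempty run of consecutive such gaps is again a loop. Start with the run of all of them, and call it generation~$1$. Given a run of generation $d$, pick the gap that contains the top of its union. The gaps to the left of the picked gap, and those to its right, form at most two runs of generation $d+1$.

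The top of a loop occurs in it only once, so the runs of generation $d+1$ have younger tops than the run from which they arose. Hence a gap picked in generation $d$ lies in all the loops of a chain of length $d$, and its links have depth at least $d$. At most $2^J-1$ gaps are picked in the first $J$ generations. Counting the first visit as well gives the bound.
\end{proof}

\subsection{Sampling the routes}
\label{sec:sampling}

From now on we work with the $K$-system of taut routes produced by Lemmas~\ref{lemma:system} and~\ref{lemma:taut}. Let $r$ be its oldest vertex and let $C$ be its cost, so that
\begin{equation}
\label{eq:costC}
C\le(1+3\eps)\,c(D).
\end{equation}
We select the routes pairwise independently, each with the same probability $p$, where
\[
(1+5\eps)/N\le p\le(1+6\eps)/N .
\]
Let $z$ be the multiset of the links of the selected routes. Let $y_{\mathrm{deep}}$ be the vector obtained by giving weight $p$ to every deep link of every route, selected or not. Weights of links that are copies of the same edge are added. By Lemma~\ref{lemma:depth} and the choice $J=\eps^{-3}$,
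\begin{equation}
\label{eq:deep}
\mathbb E[c(z)]=pC,\qquad c(y_{\mathrm{deep}})\le p\cdot\frac{9C}{\eps^2J}=9\eps pC .
\end{equation}

For each vertex $v\ne r$, sort its $K$ visits by their anchors, oldest anchor first, breaking ties arbitrarily. The last $\lceil\eps K\rceil$ visits are \emph{late} and the others are \emph{early}. This classification does not depend on the random choices. Define
\[
S_v=\#\{\text{early uncovered visits of $v$ in selected routes}\}+p\cdot\#\{\text{early covered visits of $v$}\}.
\]
We say that $v$ is \emph{bad} if $S_v<k$.

\begin{lemma}
\label{lemma:bad}
Every vertex $v\ne r$ is bad with probability at most $\eps^4$.
\end{lemma}
\begin{proof}
Since $\eps K\ge1$, the number of early visits is between $(1-2\eps)K$ and $K$. As $\eps\le1/10$, this gives
\[
(1+2\eps)k\le(1+5\eps)(1-2\eps)k\le\mathbb E[S_v]\le pK\le 2k .
\]
By Lemma~\ref{lemma:multiplicity}, selecting one route adds at most $2^J$ to $S_v$. Pairwise independence yields $\operatorname{Var}(S_v)\le 2^J\,\mathbb E[S_v]\le 2^{J+1}k$. By Chebyshev's inequality and $k\ge 2^{2J}$,
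\[
\Pr[S_v<k]\le\frac{2^{J+1}k}{4\eps^2k^2}\le t^2\,2^{-t^3}\le t^{-4}. \qedhere
\]
\end{proof}

\begin{lemma}
\label{lemma:certificate}
Let $Y\subseteq V\setminus\{r\}$. Suppose that a vertex $u\in Y$ is not bad and has a late visit whose anchor is older than every vertex of $Y$. Then $(z+y_{\mathrm{deep}})(\delta^-(Y))\ge k$.
\end{lemma}
\begin{proof}
The anchor of every early visit of $u$ is at least as old as the anchor of the given late visit, so it lies outside $Y$. Hence the gap of every early visit contains a link that enters $Y$, and these links are distinct. If the visit is uncovered and its route is selected, the link contributes $1$ to $z$. If the visit is covered, the link contributes $p$ to $y_{\mathrm{deep}}$. The total is at least $S_u\ge k$.
\end{proof}

\subsection{Repairing the deficient cuts}
\label{sec:repair}

If the oldest vertex of $Y$ is not bad, then Lemma~\ref{lemma:certificate} applies to $Y$. For the other sets we need more weight. Buying entire gaps of the bad vertices would be too expensive, since one link can lie in the gaps of arbitrarily many vertices. Instead we let each link depend on only a few vertices.

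Let $e$ be the link from position $i-1$ to position $i$ of a route $(v_0,\dots,v_\ell)$. A late visit at a position $j\ge i$ is a \emph{guard} of $e$ if there is a position $q<i$, called a \emph{witness}, such that:
\begin{itemize}
\item[(G1)] $j$ is the first position from $i$ onwards that is a late visit, of any vertex, whose gap contains position $q$;
\item[(G2)] $v_q$ is older than each of $v_{q+1},\dots,v_j$.
\end{itemize}
Guards do not depend on the random choices either.

\begin{lemma}
\label{lemma:guards}
Every link $e$ has at most $\dep(e)+1$ guards.
\end{lemma}
\begin{proof}
The gap of every guard contains $e$. Let $j<j'$ be two guards of $e$, and let $q'$ be a witness for $j'$. By (G1), the gap of $j$ does not contain $q'$, so it starts after position $q'$. In particular it does not start at position $0$, and so it is a loop. It is contained in the gap of $j'$. By (G2), the vertex $v_{q'}$, which lies in the gap of $j'$, is older than every vertex in the gap of $j$. Thus the gaps of all guards except the last one form a chain of loops that contain $e$.
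\end{proof}

We \emph{mark} a link if one of its guards is a visit of a bad vertex. Let $y_{\mathrm{in}}$ be the vector obtained by giving weight $1/(\eps N)$ to every marked link of every route.

\begin{lemma}
\label{lemma:repair}
For every outcome of the sampling and every nonempty $Y\subseteq V\setminus\{r\}$,
\[
(z+y_{\mathrm{deep}}+y_{\mathrm{in}})(\delta^-(Y))\ge k .
\]
Moreover, $\mathbb E[c(y_{\mathrm{in}})]\le10\eps C/N$.
\end{lemma}
\begin{proof}
We may assume that $(z+y_{\mathrm{deep}})(\delta^-(Y))<k$. Let $v$ be the oldest vertex of $Y$. Consider a late visit of $v$, at position $h$ of a route $(v_0,\dots,v_\ell)$, and let $q$ be the position of its anchor. The anchor is older than $v$, so $v_q\notin Y$. Let $e$ be the last link between positions $q$ and $h$ that enters $Y$, and suppose that it leads from position $i-1$ to position $i$. Then all of $v_i,\dots,v_h$ belong to $Y$.

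Let $j\ge i$ be the first late visit whose gap contains $q$. It exists and satisfies $j\le h$, because $h$ is such a visit. Since $v_q$ is the anchor of $h$, it is older than each of $v_{q+1},\dots,v_h$. So $j$ is a guard of $e$ with witness $q$.

The vertex $u=v_j$ belongs to $Y$. The anchor of the late visit $j$ is at least as old as $v_q$, and hence older than every vertex of $Y$. If $u$ were not bad, Lemma~\ref{lemma:certificate} would contradict our assumption. So $u$ is bad and $e$ is marked.

We have found a marked link entering $Y$ in the gap of each late visit of $v$. These gaps are link-disjoint and there are at least $\eps K$ of them. Therefore $y_{\mathrm{in}}(\delta^-(Y))\ge\eps K/(\eps N)=k$.

By Lemmas~\ref{lemma:bad} and~\ref{lemma:guards}, a link $e$ is marked with probability at most $\eps^4(\dep(e)+1)$. Summing over the links of all routes and applying Lemma~\ref{lemma:depth}, we get
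\[
\mathbb E[c(y_{\mathrm{in}})]\le\frac{\eps^4}{\eps N}\sum_e c(e)\bigl(\dep(e)+1\bigr)\le\frac{\eps^3}{N}\cdot\frac{10\,C}{\eps^2}. \qedhere
\]
\end{proof}

Reversing all routes and transposing the costs preserves (R1), (R2), loops, tops, tautness and depths. So the same argument applies to the reversed system, with the same selected routes and the same deep links. It gives a vector $y_{\mathrm{out}}\ge0$ such that, for every outcome and every nonempty $Y\subseteq V\setminus\{r\}$,
\begin{equation}
\label{eq:out}
(z+y_{\mathrm{deep}}+y_{\mathrm{out}})(\delta^+(Y))\ge k,
\qquad\text{and}\qquad
\mathbb E[c(y_{\mathrm{out}})]\le10\eps C/N .
\end{equation}
The same vector $z$ thus serves both directions, and only the repair is paid for twice.

\subsection{The approximation ratio}
\label{sec:together}

We can now prove our main result.

\begin{theorem}
\label{theorem:main}
There is a deterministic polynomial-time algorithm that, given a digraph with nonnegative edge costs $c$, an integer $k\ge2$ and a $k$-feasible vector $x$, computes an integral $k$-feasible vector of cost at most
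\[
\bigl(1+O((\log k)^{-1/3})\bigr)\,c(x),
\]
where the hidden constant is absolute. In particular, directed \textsf{kECSM} can be approximated within $1+O((\log k)^{-1/3})$, and the integrality gap of its cut relaxation obeys the same bound.
\end{theorem}
\begin{proof}
If $t<10$ then $k$ is bounded by an absolute constant, and it suffices to apply Lemma~\ref{lemma:completion} with $z=0$ and $y=x$.

Suppose next that $t\ge10$ and $k>n^4$. Put $\theta=\lceil k^{1/4}\rceil$ and set to zero all entries of $x$ smaller than $\theta$. Every cut loses at most $n^2\theta\le2k^{3/4}$. Multiply the vector by $k/(k-n^2\theta)$ to restore $k$-feasibility, and round up. Every nonzero entry is at least $\theta$, so the total cost is $(1+O(k^{-1/4}))c(x)$.

In the remaining case we run the four phases. Let $y=y_{\mathrm{deep}}+y_{\mathrm{in}}+y_{\mathrm{out}}$. By Lemma~\ref{lemma:repair}, $z+y$ puts weight at least $k$ on the edges entering any nonempty set that avoids $r$. For a proper subset that contains $r$, the same follows from \eqref{eq:out} applied to its complement. Hence $z+y$ is $k$-feasible, and Phase~4 returns a solution of cost at most $c(z)+2c(y)$. By \eqref{eq:deep}, Lemma~\ref{lemma:repair} and \eqref{eq:out}, its expected cost is at most
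\[
pC+2\Bigl(9\eps pC+\frac{20\eps C}{N}\Bigr)=(1+O(\eps))\frac CN .
\]
By \eqref{eq:costD} and \eqref{eq:costC} this is $(1+O(\eps))c(x)$, and $\eps=O((\log k)^{-1/3})$. The reduction to positive metric costs contributes one more factor of $1+1/k$.

It remains to remove the randomness, which we do in the standard way. The system has polynomially many routes, because $k\le n^4$. Choose a prime $P$ of polynomial size that exceeds both $N/\eps$ and the number of routes, and put $p=\lceil(1+5\eps)P/N\rceil/P$. This value lies in the range required in Section~\ref{sec:sampling}. Number the routes $1,2,\dots$. For uniformly random $a,b\in\{0,\dots,P-1\}$, select route $i$ if $(a+bi)\bmod P<pP$. These selections are pairwise independent, and each has probability $p$. We try all $P^2$ pairs $(a,b)$ and return the cheapest solution found.

Applying the algorithm to an optimal solution of the cut relaxation gives the last sentence of the theorem.
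\end{proof}

By the usual duality argument~\cite{CV}, the theorem has a form that does not mention costs.

\begin{corollary}
\label{corollary:convex}
There is a number $\alpha_k=1+O((\log k)^{-1/3})$ such that, for every digraph and every $k$-feasible vector $x$, the vector $\alpha_kx$ dominates a convex combination of $k$-edge-connected spanning multi-subgraphs.
\end{corollary}
\begin{proof}
Let $\alpha_k$ be the ratio of Theorem~\ref{theorem:main}. Let $Q$ be the set of vectors that dominate a convex combination of integral $k$-feasible vectors. We may restrict the latter to entries at most $k$, so $Q$ is a polyhedron, and it is closed upwards. If $\alpha_kx\notin Q$, then there is a rational cost vector $c\ge0$ such that every point of $Q$ costs more than $\alpha_k\,c(x)$. This contradicts the theorem.
\end{proof}

\section{Concluding remarks}
\label{sec:concluding}

We do not know the true rate at which the integrality gap tends to $1$, and we have no reason to think that it is logarithmic. The logarithm comes from Lemma~\ref{lemma:multiplicity}: repairing the links of depth above $J$ still leaves up to $2^J$ visits of a vertex in one route. It is natural to ask whether Pritchard's bound of $1+O(1/k)$ holds in digraphs.

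Our algorithm needs to buy several copies of an edge, both when it samples routes and when it detaches loops. It therefore says nothing about \textsf{kECSS} with general costs. In undirected graphs one can find a subgraph of connectivity $k-O(1)$ that costs no more than the optimum for connectivity $k$~\cite{HKZ}. A directed version of this result would be interesting even with connectivity $k-o(k)$.

Finally, we have treated only spanning connectivity. The question of Georgiadis et al.~\cite{GIPP} about subgraphs that preserve the $k$-edge-connected blocks also involves vertices of low connectivity through which other paths must pass. Lemma~\ref{lemma:system} does not apply to such vertices, and we do not settle that question here.

\end{document}
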